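\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{ntheorem}[1]{\par\smallskip\noindent{\bf Theorem~#1.}\it}{\par\smallskip}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\arb}{arb}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\size}{size}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\Cover}{\textsc{Cover}}

\title{Constant Factor Approximations for the Asymmetric Traveling Salesman Problem in Close to Linear Time}
\author{Claude}
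\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a constant factor approximation for the asymmetric traveling salesman problem whose running time is arbitrarily close to linear. On a digraph with $n$ vertices and $m$ edges, and for any $\eps\in(0,1)$, the algorithm finds a tour of cost $O(\eps^{-3})$ times the Held--Karp bound in $m^{1+o(1)}n^{\eps}$ time. The known constant factor algorithms start from an exact optimum of a linear program and then merge subtours one at a time. We remove both requirements. First, we use multiplicative weights, with a dual thresholding like that of Ahn and Guha for $b$--matching, to obtain an approximate solution with a laminar dual, and we show that sets which are tight only on average suffice for rounding. Second, we show that subtours can be merged in $n^{O(\eps)}$ batches, each of which needs one minimum cost flow computation.
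\end{abstract}

\section{Introduction}

The asymmetric traveling salesman problem (ATSP) asks for a cheapest closed walk through all vertices of a directed graph. Constant factor approximations have been known since 2018, and this paper asks how quickly one can be computed. We show that $O(m^{1+\eps})$ time suffices for every fixed $\eps>0$.

\begin{definition}
An instance of {\bf ATSP} is a strongly connected digraph $G=(V,E)$ with $n$ vertices, $m$ edges and integer costs $c_e\in[1,\poly n]$. A multiset of edges is {\bf Eulerian} if each vertex has equal in-degree and out-degree. A {\bf subtour} is a connected Eulerian multiset, and a {\bf tour} is a subtour that visits every vertex. The goal is a tour of minimum cost. Multisets are represented by their multiplicities.\footnote{Arbitrary nonnegative costs lose only a constant factor. Let $U$ be the largest distance to or from a fixed vertex. Delete the edges of cost above $2U$ and round the others up to positive multiples of $U/n^2$. Some optimal tour has at most $n^2$ edges, and every tour costs at least $U$.}
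\end{definition}

Frieze, Galbiati and Maffioli \cite{FGM} obtained the ratio $\log_2 n$ by solving a sequence of assignment problems. On an explicitly given metric their algorithm now runs in $n^{2+o(1)}$ time, using \cite{CKLPPS}. Asadpour et al.\ \cite{AGMOS} achieved $O(\log n/\log\log n)$. Svensson \cite{Svensson} found a constant ratio for node-weighted costs, and Svensson, Tarnawski and V\'egh \cite{STV} found one for all costs. Traub and Vygen \cite{TV} lowered the constant to any number above $22$, and Vygen \cite{Vygen} to less than $15$; see also \cite{HY}. These constant factor algorithms are designed to run in polynomial time. To our knowledge, no published algorithm achieves a sublogarithmic ratio in close to linear time, even on explicit metrics. For symmetric costs, in contrast, a minimum spanning tree gives ratio $2$, and the Held--Karp bound can be approximated in near linear time \cite{CQ,KWY}.

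\subsection{Existing Approaches and Challenges}

{\bf The Linear Program.} Fix a root $r\in V$. An edge \emph{enters} a set $S$ if its head is in $S$ and its tail is not. It \emph{crosses} $S$ if it enters or leaves $S$. Write $d_x(S)$ for the sum of $x_e$ over the edges entering $S$. The Held--Karp bound \cite{HK} is
\begin{equation}
\beta^*=\min\left\{c^Tx \;:\; x\ge 0 \text{ is a circulation},\quad d_x(S)\ge 1 \ \ \forall\, \emptyset\ne S\subseteq V\setminus\{r\}\right\}.
\tag{LP1}\label{lp1}
\end{equation}
A circulation enters and leaves each set equally, so a feasible $x$ has $d_x(S)\ge1$ for all nonempty $S\subsetneq V$. For a potential $\pi\in\mathbb R^V$ and $e=(u,v)$, let $c^\pi_e=c_e+\pi_u-\pi_v$. The costs $c$ and $c^\pi$ agree on circulations. A family of sets is \emph{laminar} if any two members are disjoint or nested.

The algorithms of \cite{STV,TV} take an optimum $x$ of \ref{lp1} and a dual optimum with laminar support. They build a subtour, called the backbone, and contract the sets that it misses. They then connect everything to the backbone using Svensson's merging procedure \cite{Svensson}, and recurse inside the contracted sets. Three features of this scheme stand in the way of a fast algorithm.

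\smallskip
{\bf Exact Tightness.} Complementary slackness gives $d_x(L)=1$ for each set $L$ of the laminar family. This equality is used to find circulations in which a cycle that avoids the backbone crosses no set visited by the backbone. The cost of such a cycle can be charged to its own vertices. A fast approximate solver gives only that $d_x(L)-1$ is small on average, and these errors can add up along a long chain of sets.

\smallskip
{\bf Sequential Merging.} Svensson's procedure computes a circulation on the whole graph, but may keep only one component of it. It repeatedly searches for cheap cycles with shortest path computations. It also restarts whenever it discovers a large component, which can happen polynomially often.

\smallskip
{\bf Deep Recursion.} The recursion can have linear depth. Its analysis telescopes across levels and cannot absorb a constant loss at each of them.

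\subsection{Contributions}

\paragraph{Main Results.} We work on a word RAM. All algorithms are randomized and succeed with high probability.

\begin{theorem}[{\sc Tours}]\label{thm:main}
For any $\eps\in(0,1)$, which may depend on $n$, we can find a tour of cost $O(\eps^{-3})\beta^*$ in $m^{1+o(1)}n^{\eps}$ time.
\end{theorem}

Thus every fixed exponent above $1$ admits a constant ratio. Letting $\eps$ tend to zero slowly gives, for example, ratio $O(\log^* n)$ in $m^{1+o(1)}$ time. We do not obtain an absolute constant in $m^{1+o(1)}$ time, and we leave that question open. No attempt is made to optimize constants.

From now on, assume $1/\log_2 n\le\eps\le1/4$ and put
\[
p=n^{\eps},\qquad T=\lceil \kappa\, p^3\log^2 n\rceil,
\]
where $\kappa\ge50$ is a sufficiently large absolute constant. We prove the time bound $m^{1+o(1)}p^{O(1)}$; Theorem~\ref{thm:main} follows by rescaling $\eps$. The proof uses two statements. The first supplies the fractional solution in the form that our rounding needs. For a laminar family $\cL$ with weights $y$, let $\val(U)=\sum_{L\in\cL,\,L\subseteq U}y_L$.

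\begin{theorem}[{\sc Laminar Certificate}]\label{thm:lp}
Let $1/\delta\le\poly n$ be a positive integer. In $m^{1+o(1)}\delta^{-5}$ time we can find a feasible solution $x$ of \ref{lp1}, of cost $\Lambda$ say, costs $w=c^\pi\ge0$, and a laminar family $\cL$ of subsets of $V\setminus\{r\}$ with weights $y\ge0$, such that:
\begin{enumerate}[(a)]\itemsep0pt
\item $\sum_{L:\ e\text{ enters }L}y_L\le w_e$ for every edge $e$;
\item $(1-\delta)\Lambda\le\sum_L y_L\le\beta^*$;
\item for $L\in\cL$ and $u,v\in L$, the graph $G[L]$ has a $u$--$v$ path of $w$-length at most $\val(L)$.
\end{enumerate}
\end{theorem}

The second statement is the core of the paper. It concerns a relaxation of the vertebrate pairs of \cite{STV,TV} in which no set has to be tight.

\begin{definition}[{\sc Backbone Instances}]\label{def:inst}
A backbone instance has a digraph $G'=(V',E')$ with at most $n$ vertices and $m$ edges, and a circulation $x$ with $d_x(S)\ge1$ for all nonempty $S\subsetneq V'$. It has a nonempty set $B\subseteq V'$, and a laminar family $\cT$ with weights $y\ge0$ in which each set contains some but not all vertices of $B$. Finally it has tolls $t_v\ge0$ and residues $\rho_e\ge0$. The cost of an edge $e=(u,v)$ is
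\[
c'_e=t_v+a_e+\rho_e,\qquad\text{where}\quad a_e=\sum_{L\in\cT:\ e\text{ enters }L}y_L .
\]
For parameters $\Lambda>0$ and $\delta=1/(96T^4)$ we require:
\begin{enumerate}[(B1)]\itemsep0pt
\item $\sum_v t_v\le3\Lambda$, and $d_x(\{v\})\le2$ whenever $t_v>0$, and $d_x(L)\le2$ for all $L\in\cT$;
\item $\sum_e(a_e+\rho_e)x_e\le\Lambda$;
\item $\sum_e\rho_ex_e+\sum_{L\in\cT}y_L(d_x(L)-1)\le2\delta\Lambda$.
\end{enumerate}
All numbers are polynomially bounded rationals with a polynomially bounded common denominator.
\end{definition}

\begin{theorem}[{\sc Connecting to a Backbone}]\label{thm:backbone}
Given a backbone instance, in $m^{1+o(1)}p^{O(1)}$ time we can find an Eulerian multiset of $c'$-cost $O(\eps^{-2})\Lambda$ that connects every vertex of $V'$ to $B$.
\end{theorem}

\paragraph{Technical Themes.} We describe the ideas together with their origins.

\smallskip
{\em Dual Thresholding.} Our LP solver resembles the $b$--matching algorithm of Ahn and Guha \cite{AG}. They give multiplicative weights only to the constraints that are close to the most violated one. These weights are folded into the objective of a bipartite relaxation, which is easy to solve. They also show that useful laminar structure exists away from an exact optimum. Our solver has a similar form, with cuts in place of odd sets and circulations in place of bipartite matchings. Their concave perturbation needs small sets, and we do not use it. Instead, tree packings keep the thresholded family manageable, as in \cite{Karger,CQ}, and the laminar family comes from an arborescence computation \cite{HK,Edmonds}. The bound on the number of steps adapts the multiplicative growth argument of \cite{LN,Young}. We threshold a second time before rounding: dual sets that are far from tight are discarded, and their weight becomes a small perturbation $\rho$ of the costs.

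\smallskip
{\em Laminarity without Tightness.} The algorithms of \cite{STV,TV} route $x$ in a graph with two layers, where some moves are forbidden in each layer. We allow these moves at a penalty, and prove by splitting off that the total penalty is at most twice the slack in (B3). If a cycle that avoids the backbone does cross a set, then the penalty pays for retiring that set.

\smallskip
{\em Merging in Batches.} We keep the outline of Svensson's procedure \cite{Svensson}: an initial family of large subtours, cheap connecting cycles, and restarts. However, we aim only to reduce the number of components by a factor $p$. With this weaker goal, every round either finishes or makes a large amount of progress. Cheap cycles are never searched for. They are remembered when they happen to turn up.

\smallskip
{\em Approximations as Subroutines.} We process the laminar family in $O(1/\eps)$ size classes, so a constant loss per level is affordable. Each missed set contains fewer than $p$ minimal sets of the next class. A known polynomial time approximation is fast enough on instances of that size.

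\paragraph{Roadmap.} Section~\ref{sec:lp} proves Theorem~\ref{thm:lp}. Section~\ref{sec:cover} constructs the covering procedure for backbone instances, and Section~\ref{sec:merge} uses it to prove Theorem~\ref{thm:backbone}. Section~\ref{sec:round} proves Theorem~\ref{thm:main}.

\section{Thresholding, Circulations, and Laminar Duals}\label{sec:lp}

We use two known results. Vertex capacities reduce to edge capacities by splitting vertices.

\begin{theorem}[\cite{CKLPPS,BNW}]\label{thm:flow}
Given a digraph with $m$ edges and polynomially bounded integer costs, lower bounds and capacities, an integral minimum cost circulation can be found in $m^{1+o(1)}$ time. In the same time one can find polynomially bounded integer potentials under which no residual edge has negative reduced cost.
\end{theorem}

\begin{theorem}[\cite{Karger}; see also \cite{CQ,KWY}]\label{thm:trees}
Given a connected weighted undirected graph, in $\tilde O(m)$ time one can find $O(\log n)$ spanning trees such that, with high probability, every cut of weight at most $1.1$ times the minimum contains at most two edges of one of the trees.
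\end{theorem}

\subsection{Laminar Families from Arborescences}

For costs $w\ge0$, let $\arb(w)$ be the minimum cost of a spanning arborescence directed away from $r$. Edmonds' algorithm \cite{Edmonds}, which runs in $\tilde O(m)$ time \cite{Tarjan}, computes a laminar family $\cL$ of subsets of $V\setminus\{r\}$ and weights $y\ge0$. They satisfy Theorem~\ref{thm:lp}(a) and $\sum_Ly_L=\arb(w)$. Call an edge \emph{tight} if (a) holds with equality. The algorithm creates each non-singleton set of $\cL$ by contracting a cycle of tight edges through its children.

\begin{lemma}\label{lem:arb}
This family satisfies Theorem~\ref{thm:lp}(c). If $w=c^\pi\ge 0$, then $\arb(w)\le\beta^*$.
\end{lemma}

\begin{proof}
We claim that $G[L]$ has a $u$--$v$ path of tight edges that enters each set of $\cL$ at most once and enters no set containing $u$. Follow the cycle of $L$ from the child containing $u$ to the child containing $v$, and traverse each child by induction. An edge arriving at a vertex $z$ of a child enters only subsets of that child which contain $z$. The path from $z$ inside the child does not enter these again. This proves the claim, and the path has length at most $\val(L)$.

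For an optimum $x^*$ of \ref{lp1}, (a) gives $\sum_Ly_L\le\sum_Ly_Ld_{x^*}(L)\le w^Tx^*=\beta^*$.
\end{proof}

It therefore suffices to find a feasible $x$ and a potential with $c^\pi\ge0$ and $\arb(c^\pi)\ge(1-\delta)c^Tx$.

\subsection{A Dual Thresholding Algorithm}

In the remainder of this section assume $\delta\le1/20$. Algorithm~\ref{alg:lp} maintains an integral circulation $x$ that only grows, and a number $\lambda$ with $d_x(S)\ge\lambda$ for all nonempty $S\subseteq V\setminus\{r\}$. An \emph{epoch} raises $\lambda$ by a factor $1.1$.

At the start of an epoch, apply Theorem~\ref{thm:trees} to the weights $x$, ignoring directions. Let $\cF$ list, for each tree, the sets $S\not\ni r$ that are crossed by one or two of its edges. Repetitions are allowed. The undirected cut of $S$ has weight $2d_x(S)$, so $\cF$ contains every $S$ with $d_x(S)<1.1\lambda$. Let $M\ge n$ be a fixed $\poly n$ upper bound on $|\cF|$, and set
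\[
K=10(1+\ln M)/\delta,\qquad \eta=\delta/(2K),\qquad \xi=\delta/n .
\]
The weights, the potential function and the thresholded family are
\[
z_S=e^{-Kd_x(S)/\lambda},\qquad \Phi=\sum_{S\in\cF}z_S,\qquad \cF^*=\{S\in\cF: d_x(S)\le2\lambda\}.
\]
Let $g_e$ be the sum of $z_S$ over the sets $S\in\cF^*$ that $e$ enters. Within an epoch, $\Phi$ and every $g_e$ are nonincreasing. The epoch ends once $\Phi\le e^{-1.1K}$, which implies $d_x(S)\ge1.1\lambda$ for all $S$. Until then thresholding loses very little:
\begin{equation}\label{eq:tail}
\sum_{S\in\cF\setminus\cF^*}z_S\le Me^{-2K}\le Me^{-0.9K}\Phi\le\xi\Phi/4 .
\end{equation}
The algorithm also keeps an estimate $\beta\ge1$ of $\beta^*$.

\begin{lemma}[Proved in Section~\ref{sec:gains}]\label{lem:gains}
While $\Phi>e^{-1.1K}$, in $\tilde O(m)$ time we can compute nonnegative multiples $\gamma_e$ of $\xi/3$ with
$\beta(g_e/\Phi-\xi)\le\gamma_e\le\beta g_e/\Phi$ for all $e$.
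\end{lemma}

A \emph{step} sets $u_e=\lfloor\eta x_e\rfloor$ and adds to $x$ an integral optimum $\Delta$ of
\begin{equation}
\max\Big\{\sum_e\big(\gamma_e\min\{\Delta_e,u_e\}-c_e\Delta_e\big)\;:\;\Delta\ge0\text{ is a circulation}\Big\}.
\tag{LP2}\label{lp2}
\end{equation}
This is a minimum cost circulation problem with two copies of each edge. One has capacity $u_e$ and cost $c_e-\gamma_e$. The other has cost $c_e$ and capacity $1+\sum_fu_f$, which no optimum reaches because $c>0$. Theorem~\ref{thm:flow} therefore also gives a potential $\pi'$ with
\begin{equation}\label{eq:opt}
c^{\pi'}_e\ge0\ \text{ for all }e,\qquad c^{\pi'}_e\ge\gamma_e\ \text{ whenever }\Delta_e<u_e .
\end{equation}

\begin{algorithm}[t]
\small
\begin{enumerate}\itemsep0pt
\item For each edge take a closed walk through it, using a fixed in-tree and out-tree at $r$. Let $x^0$ be $\lceil1/\eta\rceil$ times the sum of these walks. Set $x=x^0$, $\lambda=\beta=1$ and $\pi=0$.
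\item While $\lambda<c^Tx^0/\delta$, run an {\bf epoch}:
\begin{enumerate}[(a)]\itemsep0pt
\item Compute the trees that define $\cF$.
\item While $\Phi>e^{-1.1K}$, run a {\bf phase}. Set $\Phi_0=\Phi$ and perform at most $R$ steps, stopping as soon as $\Phi\le\max\{(1-\delta)\Phi_0,\,e^{-1.1K}\}$. If this condition is not met after $R$ steps, the phase {\bf fails}: set $\pi$ to the average of its $R$ potentials $\pi'$, and set $\beta\leftarrow(1+\delta)\beta$.
\item Set $\lambda\leftarrow1.1\lambda$.
\end{enumerate}
\item Output $x/\lceil\lambda\rceil$ and $\pi$.
\end{enumerate}
\caption{Dual thresholding for \ref{lp1}. Here $R=\Theta(\delta^{-1}\eta^{-1}\log n)$ with a large constant.}\label{alg:lp}
\end{algorithm}

\begin{lemma}\label{lem:epoch}
At any time, the steps of the current epoch have cost at most $(1+3\delta)\beta\cdot0.1\lambda$ in total.
\end{lemma}

\begin{proof}
For one step put $s=\frac{K}{\beta\lambda}\sum_e\gamma_e\min\{\Delta_e,u_e\}$. The optimum of \ref{lp2} is nonnegative, so $c^T\Delta\le s\beta\lambda/K$. For $S\in\cF^*$ put
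\[
\tau_S=\frac K\lambda\sum_{e\text{ enters }S}\min\{\Delta_e,u_e\}\le\frac K\lambda\cdot2\eta\lambda=\delta .
\]
By Lemma~\ref{lem:gains}, $s\Phi\le\sum_{S\in\cF^*}z_S\tau_S$, and in particular $s\le\delta$. Since $1-e^{-\tau}\ge(1-\delta)\tau$ on $[0,\delta]$, the step lowers $\Phi$ by at least $(1-\delta)s\Phi$.

The epoch starts with $\Phi\le Me^{-K}$, and $\Phi>e^{-1.1K}$ before each step. Hence the values $s$ sum to at most
\[
\frac{0.1K+\ln M}{1-\delta}+\delta\le\frac{1+\delta}{1-\delta}\cdot0.1K\le(1+3\delta)\cdot 0.1K .
\]
The lemma follows because $\beta$ never decreases.
\end{proof}

\begin{lemma}\label{lem:fail}
At all times $c^\pi\ge0$ and $\arb(c^\pi)\ge(1-5\delta)\beta$.
\end{lemma}

\begin{proof}
This holds initially. Suppose it holds at the start of a phase that fails. Then $\beta\le2\beta^*$ by Lemma~\ref{lem:arb}, so Lemma~\ref{lem:epoch} keeps every $x_e$ below a fixed polynomial in $n$. As $x_e\ge1/\eta$, a step with $\Delta_e\ge u_e$ multiplies $x_e$ by at least $1+\eta/2$. By the choice of $R$, this happens to each edge in at most $\delta R$ steps.

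Let $g^{\rm end}$ be the value of $g$ at the end of the phase. In every other step, \eqref{eq:opt} and monotonicity give $c^{\pi'}_e\ge\beta(g^{\rm end}_e/\Phi_0-\xi)$. The average potential therefore satisfies $c^\pi\ge0$ and
\[
c^\pi_e\ge(1-\delta)\beta\,(g^{\rm end}_e/\Phi_0-\xi).
\]
An arborescence $A$ enters every set of $\cF^*$. By \eqref{eq:tail} and the failure of the phase, $\sum_{e\in A}g_e^{\rm end}\ge(1-\delta)^2\Phi_0$. Thus $c^\pi(A)\ge(1-\delta)\beta((1-\delta)^2-\delta)\ge(1-4\delta)\beta$. This is at least $(1-5\delta)$ times the new value of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The output is feasible because the cut values of $x$ are integers of size at least $\lambda$. The increments $0.1\lambda$ sum to less than the final $\lambda$. By Lemma~\ref{lem:epoch}, the output costs $\Lambda\le\delta+(1+3\delta)\beta\le(1+4\delta)\beta$. Lemma~\ref{lem:fail} then gives $\arb(c^\pi)\ge(1-9\delta)\Lambda$. Run the algorithm with $\delta/20$ in place of $\delta$ and apply Lemma~\ref{lem:arb}.

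There are $O(\log n)$ epochs, each with $O(K/\delta)$ phases that do not fail. Since $\beta\le2\beta^*$, at most $O(\delta^{-1}\log n)$ phases fail. The total is $O(\delta^{-5}\log^4n)$ steps, each taking $m^{1+o(1)}$ time. All output numbers are polynomially bounded and have a polynomially bounded common denominator.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:gains}}\label{sec:gains}

We compute, for each $e$, the sum of $z_S$ over \emph{all} sets of $\cF$ that $e$ enters. By \eqref{eq:tail} this is within $\xi\Phi/4$ of $g_e$. Dividing by $\Phi$, subtracting $\xi/3$, multiplying by $\beta$, rounding down and replacing negative values by zero then gives $\gamma_e$.

Consider one tree, rooted at $r$. Number the other vertices $1,\dots,n-1$ so that each path of a heavy path decomposition is consecutive. Let $D_i$ be the set of descendants of $i$, including $i$, and let $D_0=\emptyset$. The sets contributed by this tree are $S_{ij}=D_i\triangle D_j$ for $0\le i<j<n$. For each vertex $v$, the indices $i$ with $v\in D_i$ form $O(\log n)$ intervals. Consequently the pairs $(i,j)$ for which a given edge enters $S_{ij}$ form $O(\log^2n)$ disjoint rectangles.

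Sweep $i$ upwards, keeping a pair $(z_j,h_j)$ for each $j$. Here $z_j$ is the weight of $S_{ij}$, and $h_j$ accumulates the past values of $z_j$. When a rectangle of $e$ opens or closes, multiply $z_j$ by $e^{-Kx_e/\lambda}$ or its reciprocal on an interval of indices. After the updates for row $i$, perform $h_j\leftarrow h_j+z_j$ for all $j>i$. Both operations apply a nonnegative $2\times2$ matrix to an interval. A segment tree with lazy updates supports them, together with interval sums, in $O(\log n)$ operations. The total weight of a rectangle is the difference of two interval sums of $h$, and the final sum of $h$ is the contribution of the tree to $\Phi$. This takes $\tilde O(m)$ operations for all trees.

Before the final subtractions, only nonnegative numbers are added and multiplied. Floating point numbers with $O(\log n)$ bits of mantissa and exponent thus give the sums of $h$, which are at most $\Phi$, to any inverse polynomial relative error. This suffices for $\gamma$. The tests in Algorithm~\ref{alg:lp} use an overestimate of $\Phi$ with relative error at most $\delta^2$, which the slack in the inequalities above absorbs. \qed

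\section{Covering when the Sets are Not Tight}\label{sec:cover}

Fix a backbone instance. We write $t(D)$ for the total toll of the vertices of a subtour $D$. The following procedure plays the role of Subtour Cover in \cite{TV}.

\begin{theorem}\label{thm:cover}
There is a procedure \Cover{} that behaves as follows on any sequence of at most $T$ calls. A call receives a partition of $V'$ into a set $P_0\supseteq B$ and some {\bf parts}. It returns an Eulerian multiset $F$ in $m^{1+o(1)}$ time. The components of $F$ that have an edge and avoid $P_0$ are called {\bf pieces}. Suppose that each part is a single vertex or the vertex set of a connected union of earlier pieces. Then:
\begin{enumerate}[(i)]\itemsep0pt
\item $F$ enters every part;
\item $c'(F)\le28\Lambda$;
\item each piece $D$ has $c'(D)\le9t(D)+\ex(D)$, where the numbers $\ex(D)\ge0$ sum to at most $\Lambda$ over all pieces of all calls.
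\end{enumerate}
\end{theorem}

We need the splitting off theorem of Frank and Jackson. It says that a vertex of an Eulerian multigraph can be completely split off without changing the local edge-connectivities between the other vertices. Scaling to integers and applying it to every vertex outside a set $X$ gives the following form, which we use only in the analysis.

\begin{theorem}[\cite{Frank,Jackson}]\label{thm:split}
Let $x$ be a rational circulation with $d_x(S)\ge1$ for all nonempty proper vertex sets $S$, and let $X$ be a nonempty set of vertices. Then $x$ is a nonnegative combination of closed walks avoiding $X$ and of walks that meet $X$ exactly at their two ends, such that for every nonempty $X'\subsetneq X$ the walks from $X\setminus X'$ to $X'$ have total weight at least $1$.
\end{theorem}

\subsection{Two Layers with Penalties}

Let $\bar a_e$ be the total weight of the sets of $\cT$ that $e$ leaves. All $a_e$ and $\bar a_e$ can be computed in $\tilde O(m)$ time by lowest common ancestor queries in $\cT$.

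The \emph{layered graph} has two copies $v^0,v^1$ of each vertex, which are identified when $v\in B$. Each edge $e=(u,v)$ has three copies, with penalties as shown:
\[
e^{00}=(u^0,v^0):\ a_e,\qquad e^{01}=(u^0,v^1):\ 0,\qquad e^{11}=(u^1,v^1):\ \bar a_e .
\]
A walk can return from layer $1$ to layer $0$ only through $B$.

\begin{lemma}\label{lem:lift}
In $m^{1+o(1)}$ time we can find a circulation $f$ in the layered graph whose three values on the copies of each edge $e$ sum to $x_e$, and whose total penalty is at most $4\delta\Lambda$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:split} to $x$ with $X=B$. Consider a walk $P$ of the decomposition and a set $L\in\cT$. Let $k_L(P)$ be the number of times $P$ enters $L$, minus one if $P$ runs from $B\setminus L$ to $B\cap L$. Put $k(P)=\sum_Ly_Lk_L(P)\ge0$. Each $L$ separates $B$, so the weighted sum of $k(P)$ over all walks is at most $\sum_Ly_L(d_x(L)-1)\le2\delta\Lambda$. It suffices to lift each walk with penalty at most $2k(P)$.

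A closed walk avoiding $B$ is placed in layer $0$ and has penalty $k(P)$. Now let $P$ run from $b\in B$ to $b'\in B$. The sets containing $b$ but not $b'$ form a chain. If the chain is nonempty, let $A$ be its largest set and let $e^*$ be the first edge of $P$ that leaves $A$. Otherwise let $e^*$ be the first edge of $P$. Use the $00$ copies before $e^*$, the $01$ copy of $e^*$, and the $11$ copies afterwards.

The edges before $e^*$ lie inside $A$. By laminarity they enter only subsets of $A$, and these do not contain $b'$. Their penalty is therefore at most $k(P)$. Next, $P$ leaves a set $L$ exactly $k_L(P)+1$ times if $L$ is in the chain, and $k_L(P)$ times otherwise. Each set of the chain has already been left once by the time $e^*$ is traversed. So the edges after $e^*$ also have penalty at most $k(P)$.

To compute a lift of least penalty, write $q_e=f(e^{11})$ and $q'_e=f(e^{01})+f(e^{11})$. The constraints are $0\le q_e\le q'_e\le x_e$ and conservation at $v^1$ for $v\notin B$. Conservation elsewhere follows because $x$ is a circulation. The penalty is $\sum_e(\bar a_eq_e+a_e(x_e-q'_e))$. Subdivide $e$ into halves carrying $q_e$ and $q'_e$, merge $B$ into one vertex, and join that vertex to the midpoint of $e$ by a free edge carrying $q'_e-q_e$. This is a minimum cost circulation problem.
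\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

Compute $f$ once. Put $\ex(e)=a_e+\rho_e$, and let $\ex(D)$ be the sum of this quantity over the multiset $D$. Let $J$ be the set of edges of the pieces returned so far. Each set of $\cT$ is \emph{live} or \emph{retired}, and initially all are live. After $i$ calls the following invariants hold.
\begin{enumerate}[($\mathcal I$1)]\itemsep0pt
\item No edge of $J$ crosses a live set.
\item The retired sets have total weight at most $24i\delta\Lambda$.
\item $\sum_{e\in J}\ex(e)\le48iT^2\delta\Lambda$.
\end{enumerate}

\paragraph{The network.} For each part $W$, the flow $f$ sends at least one unit into $W$. Choose a layer $\sigma_W$ in which at least half a unit arrives. Modify the layered graph as follows.
\begin{itemize}\itemsep0pt
\item Add a \emph{gate} vertex for $W$, through which exactly one unit must pass.
\item For each copy of an edge that enters $W$ and has its head in layer $\sigma_W$, add a duplicate with its head at the gate.
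\item Add a free edge from the gate to $v^{\sigma_W}$ for every $v\in W$.
\item For each $v\notin B$ with $t_v>0$, give $v^0$ and $v^1$ capacity $4$ each.
\end{itemize}
Let $j_e$ be $\rho_e$ plus the weight of the retired sets that $e$ enters. A copy or duplicate $\hat e$ of $e$ has objective coefficient
\[
c'_e+\frac{\pen(\hat e)}{\delta}+\frac{j_e}{T^2\delta},
\]
where $\pen(\hat e)$ is its penalty.

Take $2f$, and for each $W$ divert one unit of the flow arriving in layer $\sigma_W$ through the gate to its original heads. By (B1) this is a feasible circulation. We have $c'^Tx\le7\Lambda$ by (B1) and (B2). Also $j^Tx\le2\delta\Lambda+48T\delta\Lambda\le T^2\delta\Lambda$ by (B1), (B3) and ($\mathcal I$2). The objective value is thus at most $2(7+4+1)\Lambda=24\Lambda$. Theorem~\ref{thm:flow} gives an integral circulation with
\begin{equation}\label{eq:three}
c'\text{-cost}\le24\Lambda,\qquad \text{penalty}\le24\delta\Lambda,\qquad j\text{-cost}\le24T^2\delta\Lambda .
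\end{equation}

\paragraph{The output.} Project this circulation to $G'$, and call the resulting edges \emph{flow edges}. The unit through the gate of $W$ arrives on an edge with head $v\in W$ and continues from some $v'\in W$. Add a simple $v$--$v'$ path inside $W$ consisting of edges of $J$. Such an \emph{inner path} exists by the assumption on the parts. The result $F$ is Eulerian and satisfies (i). The inner paths are vertex disjoint, so they cost at most $3\Lambda+48T^3\delta\Lambda\le4\Lambda$. This proves (ii).

\paragraph{The pieces.} Decompose the integral circulation into cycles. Each cycle, with its inner paths, gives a closed walk in one component of $F$. If that component is a piece, the cycle avoids $B$. It therefore stays in one layer, where we regard the gate of $W$ as lying in layer $\sigma_W$.

The closed walk enters each live set as often as it leaves it, and by ($\mathcal I$1) it does so only on flow edges. Layer $0$ penalizes every entry and layer $1$ penalizes every exit. In either case, the total weight of the entries into live sets is at most the penalty of the cycle. With \eqref{eq:three}, this has two consequences.
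\begin{itemize}\itemsep0pt
\item The live sets crossed by pieces have total weight at most $24\delta\Lambda$. We retire them.
\item The flow edges of the pieces have total $\ex$-value at most $24\delta\Lambda+24T^2\delta\Lambda\le48T^2\delta\Lambda$. We add them to $J$.
\end{itemize}
The invariants are preserved. Counting inner paths as well, the pieces of one call have total $\ex$-value at most $96T^3\delta\Lambda$. Over $T$ calls this is at most $96T^4\delta\Lambda=\Lambda$.

Finally, a vertex $v\notin B$ with $t_v>0$ is entered at most $8$ times through $v^0$ and $v^1$. It is entered at most once more, by the edge into a gate or by the inner path that follows it. Hence $c'(D)\le9t(D)+\ex(D)$ for each piece, which proves (iii). \qed

\section{Proof of Theorem~\ref{thm:backbone}}\label{sec:merge}

\paragraph{An Overview.} We grow an Eulerian multiset $Q$, initially empty, and always regard the vertices of $B$ as connected to each other. Let $P_0$ be the component of $Q$ that contains $B$, and let $N$ be the number of other components, including isolated vertices. Each of these will be a single vertex or a connected union of pieces. The following lemma describes one \emph{pass}.

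\begin{lemma}\label{lem:pass}
With $O(p^3\log n)$ calls to \Cover{} and $\tilde O(m)p^{O(1)}$ further time, we can extend $Q$ so that at most $N/p$ components avoid $B$. The extension consists of the output of one call and of pieces $D$ with $\sum_Dt(D)=O(\Lambda/\eps)$.
\end{lemma}

We can afford the entire output of one call, but not of many. So the earlier calls of a pass contribute only selected pieces, which we charge to their own vertices. A vertex should be charged only once. To this end we keep a piece only as part of a set that no known cheap piece crosses. Two things can go wrong: a new piece may be much larger than the ones known at its vertices, or it may be a cheap piece that we did not know. If either happens often, we learn from it and start over.

\subsection{The Algorithm for One Pass}

The set $P_0$ is fixed during the pass, and all pieces of the pass avoid it. Give each vertex the weight $\omega_v=t_v+\Lambda/n$. The total weight is at most $\Omega=4\Lambda$. For a piece or a vertex set $D$, let $\omega(D)$ be the weight of its vertices. Let $\size(D)$ be the least power of two that is at least $\omega(D)$. Sizes lie in $[\Lambda/n,2\Omega]$ and so take $O(\log n)$ values. Put $C=2^{12}$. Since $\ln C\ge8$, we have $C^\eps-1\ge8\eps$.

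\begin{definition}[{\sc Anchors and Owners}]
We keep a family of pieces called {\bf anchors}. Every vertex $v$ has one {\bf owner}, which is either an anchor containing $v$ or the singleton $\{v\}$. Let $\ell(v)$ be the size of its owner. A piece $D$ is {\bf covered} if its vertices $v$ with $C\ell(v)\ge\size(D)$ carry at least half of $\omega(D)$.

To {\bf promote} an uncovered piece $D$, make it an anchor and transfer to it the ownership of all $v\in D$ with $C\ell(v)<\size(D)$. Whenever an anchor $A$ owns weight less than $\eps\omega(A)$, it is {\bf dismissed}, and its remaining vertices become their own owners.
\end{definition}

The dismissal rule ensures that
\begin{equation}\label{eq:owners}
\sum_{\text{anchors }A}\omega(A)\le\Omega/\eps,\qquad\sum_{\text{owners }O}\omega(O)\le2\Omega/\eps .
\end{equation}
We also keep a \emph{list} of pieces. The pass is divided into \emph{attempts}, during each of which the owners and the list are fixed. An attempt grows a multiset $H$ that contains $Q$ and the anchors, and it marks some vertices as \emph{spent}. Order the owners by size, breaking ties in a fixed way.

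\begin{definition}[{\sc Closed Sets}]
Let $Z$ be a union of components of $H$ other than $P_0$. Its {\bf leader} is the largest owner contained in it. The set $Z$ is {\bf closed} if no listed piece of size at most $C$ times the size of the leader meets both $Z$ and its complement.

A piece is {\bf useful} if it is not contained in a component of $H$. A useful piece $D$ is {\bf surprising} if it contains a spent vertex $v$ with $C\ell(v)\ge\size(D)$.
\end{definition}

The owner of $v$ lies in the same component of $H$ as $v$. Hence $\ell(v)$ is at most the size of the leader of $Z$ for all $v\in Z$. Algorithm~\ref{alg:pass} gives the pass. We call an execution that starts at Step~\ref{st:call} a \emph{round}.

\begin{algorithm}[t]
\small
Start with no anchors and an empty list.
\begin{enumerate}\itemsep0pt
\item\label{st:start} Begin an {\bf attempt}. Let $H$ consist of $Q$ and the anchors. No vertex is spent.
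\item\label{st:call} Call \Cover{} on the components of $H$, and let $F$ be the output.
\item\label{st:promote} If the uncovered pieces of $F$ have total weight above $\Omega/p$, promote them all and go to Step~\ref{st:start}.
\item\label{st:link} Declare the components of $H\cup F$ that avoid $P_0$ {\bf active}. While there is an active component, take the one with the smallest leader, say $Z$.
\begin{enumerate}[(a)]\itemsep0pt
\item If $Z$ is closed, {\bf record} it and make it inactive.
\item Otherwise take a listed piece showing that $Z$ is not closed. Call it a {\bf link}, paid for by the leader of $Z$. Merge all components that it meets. The result is active only if all of them were.
\end{enumerate}
\item\label{st:done} If at most $N/p$ sets were recorded, return $H$, $F$ and the links of this round.
\item\label{st:learn} If more than half of the recorded sets contain a surprising piece of $F$, add one such piece from each of them to the list and go to Step~\ref{st:start}.
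\item\label{st:commit} {\bf Commit} each recorded set $Z$ that contains no surprising piece: add to $H$ the useful pieces of $F$ and the links from which $Z$ was formed, and mark the vertices of $Z$ spent. Go to Step~\ref{st:call}.
\end{enumerate}
\caption{One pass.}\label{alg:pass}
\end{algorithm}

Recorded sets are disjoint, and a committed set becomes a component of $H$. In particular, every call satisfies the hypothesis of Theorem~\ref{thm:cover}. Every inactive component in Step~\ref{st:link} contains $P_0$ or a recorded set. So the multiset returned in Step~\ref{st:done} has at most $N/p$ components that avoid $P_0$, and these are single vertices or unions of pieces.

\subsection{The Number of Rounds}

\begin{lemma}\label{lem:commits}
An attempt executes Step~\ref{st:commit} at most $2p$ times.
\end{lemma}

\begin{proof}
Since $F$ enters every part, each recorded set contains at least two components of $H$. Step~\ref{st:commit} commits more than $N/(2p)$ sets, so it reduces the number of components of $H$ by more than $N/(2p)$. At most $N$ components avoid $P_0$ at the start of the attempt.
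\end{proof}

\begin{lemma}\label{lem:promote}
Step~\ref{st:promote} causes at most $p^2/\eps$ restarts.
\end{lemma}

\begin{proof}
Consider $\Psi=\sum_v\omega_v\ell(v)^\eps$, which lies in $[0,\Omega(2\Omega)^\eps]$. Transferring a vertex $v$ raises $\Psi$ by at least $(C^\eps-1)\omega_v\ell(v)^\eps\ge8\eps\omega_v\ell(v)^\eps$, where $\ell(v)$ is the old value. Let $\Gamma$ be the total increase due to transfers.

Dismissing an anchor $A$ lowers $\Psi$ by at most $\eps\omega(A)\size(A)^\eps$. When it was promoted, $A$ owned more than half of its weight. It has since lost at least $(1/2-\eps)\omega(A)\ge\omega(A)/4$ by transfers, and these contributed at least $2\eps\omega(A)\size(A)^\eps$ to $\Gamma$. Dismissals therefore cancel at most half of $\Gamma$, and $\Gamma\le2\Omega(2\Omega)^\eps$.

The pieces of one call are disjoint. Each restart thus transfers weight at least $\Omega/(2p)$, and adds at least $4\eps(\Omega/p)(\Lambda/n)^\eps$ to $\Gamma$. The number of restarts is at most $p(8n)^\eps/(2\eps)\le p^2/\eps$.
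\end{proof}

\begin{lemma}\label{lem:learn}
Step~\ref{st:learn} causes $O(p\log n)$ restarts.
\end{lemma}

\begin{proof}
For each possible size $s$, take the $N$ components of $Q$ other than $P_0$ and merge them along the listed pieces of size at most $s$. Call the resulting sets \emph{$s$-classes}. The number of classes, summed over $s$, is initially $O(N\log n)$. It never increases, because the list only grows. We show that each piece added to the list lowers this sum by at least one. The lemma follows, since a restart adds more than $N/(2p)$ pieces.

Let $D$ be an added piece, let $s=\size(D)$, and let $v\in D$ be a spent vertex with $C\ell(v)\ge s$. The component $Z$ of $H$ containing $v$ is the last committed set containing $v$. It is closed, because the list and the owners have not changed during the attempt. Its leader has size at least $\ell(v)$, so $Z$ is a union of $s$-classes. As $D$ is useful, it meets both $Z$ and its complement. So $D$ meets two different $s$-classes.

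The recorded set that contains $D$ is also closed and contains $v$, so it too is a union of $s$-classes. The added pieces lie in different recorded sets. Hence those of size $s$ merge disjoint collections of $s$-classes, and each one lowers the number of $s$-classes.
\end{proof}

\subsection{The Cost of a Pass}

\begin{lemma}\label{lem:cost}
In the last attempt, the anchors, the committed pieces of the outputs $F$, and the committed or returned links have total weight $O(\Omega/\eps)$.
\end{lemma}

\begin{proof}
The anchors are bounded by \eqref{eq:owners}. The uncovered pieces of a committing round weigh at most $\Omega/p$, because Step~\ref{st:promote} did not restart. By Lemma~\ref{lem:commits} they weigh at most $2\Omega$ altogether.

A covered piece $D$ that is committed is useful and not surprising. Its vertices with $C\ell(v)\ge\size(D)$ are therefore unspent, and they carry at least half of its weight. They become spent in this round, and the pieces of one round are disjoint. So these pieces also weigh at most $2\Omega$ altogether.

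A link paid for by an owner $O$ weighs at most $C\size(O)\le2C\omega(O)$. After paying, $O$ lies either in an inactive component or in an active component with a larger leader. This is because its component had the smallest leader among the active ones. So $O$ pays at most once per round. A link is committed only if it was used to form a recorded set, and then the merged component was active. In that case $O$ is not the leader of the committed set, and it never pays again in this attempt. Each owner thus pays for at most one committed link and one link of the final round. By \eqref{eq:owners}, the links weigh at most $8C\Omega/\eps$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pass}]
The bound on the tolls follows from Lemma~\ref{lem:cost} and $t(D)\le\omega(D)$. By Lemmas~\ref{lem:commits}--\ref{lem:learn} and $1/\eps\le\log_2n$, there are $O(p^3\log n)$ rounds. Each restart adds disjoint pieces, so the anchors and the list have total description length $\tilde O(m)p^{O(1)}$.

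To implement Step~\ref{st:link}, represent each listed piece by a path on its vertices, with its size as the key of each edge. Keep the edges incident to each component in a mergeable heap, and discard internal edges when they reach the top. A round then takes time near linear in $m$ and the description length, apart from the call to \Cover.
\end{proof}

We can now conclude Theorem~\ref{thm:backbone}.

\begin{ntheorem}{\ref{thm:backbone}}
Given a backbone instance, in $m^{1+o(1)}p^{O(1)}$ time we can find an Eulerian multiset of $c'$-cost $O(\eps^{-2})\Lambda$ that connects every vertex of $V'$ to $B$.
\end{ntheorem}

\begin{proof}
Initially $N<n$, so $N=0$ after at most $\lceil1/\eps\rceil$ passes. These make $O(p^3\log^2n)$ calls, which is at most $T$ when $\kappa$ is large enough. No piece needs to be bought twice. By Theorem~\ref{thm:cover} and Lemma~\ref{lem:pass}, each pass costs $28\Lambda+9\cdot O(\Lambda/\eps)$ plus the $\ex$-values of its pieces. The latter sum to at most $\Lambda$ over all passes.
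\end{proof}

\section{Rounding the Fractional Solution}\label{sec:round}

The last ingredient is a polynomial time algorithm, which we run only on instances with at most $p+1$ vertices.

\begin{theorem}[\cite{TV}]\label{thm:tv}
Given a strongly connected digraph with nonnegative costs, one can compute in polynomial time a tour of cost at most $23$ times the optimum of \ref{lp1} for that digraph.
\end{theorem}

Apply Theorem~\ref{thm:lp} with $\delta=1/(96T^4)$. All costs in this section are measured in $w$, which agrees with $c$ on Eulerian multisets. We threshold the dual by setting
\[
\cK=\{L\in\cL: d_x(L)\le2\},\qquad \rho_e=w_e-\sum_{L\in\cK:\ e\text{ enters }L}y_L\ \ge0 .
\]
The quantity $\val(\cdot)$ still refers to all of $\cL$. Disjoint sets have total value at most $\sum_Ly_L\le\Lambda$.

\begin{lemma}\label{lem:thresh}
$\sum_e\rho_ex_e+\sum_{L\in\cK}y_L(d_x(L)-1)\le2\delta\Lambda$.
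\end{lemma}

\begin{proof}
Since $w^Tx=\Lambda$, the left side equals $\Lambda-\sum_{L\in\cK}y_L$. By Theorem~\ref{thm:lp}(a) and (b),
\[
\sum_{L\in\cL\setminus\cK}y_L\le\sum_{L\in\cL}y_L(d_x(L)-1)\le\Lambda-\sum_{L\in\cL}y_L\le\delta\Lambda .
\]
Adding the bounds for $\Lambda-\sum_{L\in\cL}y_L$ and for $\sum_{L\in\cL\setminus\cK}y_L$ gives the claim.
\end{proof}

Algorithm~\ref{alg:round} maintains a subtour $H$ through $r$, with the invariant that $H$ visits every $L\in\cK$ with $|L|\ge s$.

\begin{algorithm}[t]
\small
Let $H$ be the empty subtour at $r$. For $s=n,\,n/p,\,n/p^2,\dots$, up to and including the first value $s\le1$:
\begin{enumerate}\itemsep0pt
\item First Phase: {\bf reaching the missed sets.}
\begin{enumerate}[(a)]\itemsep0pt
\item Call the maximal sets of $\cK$ missed by $H$ {\bf atoms}, and choose a {\bf hub} vertex in each. Contract each atom $U$ to a vertex of toll $3\val(U)$. Every other vertex has toll $0$ and is its own hub.
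\item Let $B=V(H)$, and let $\cT$ consist of the sets of $\cK$ visited by $H$. Apply Theorem~\ref{thm:backbone}.
\item Extend each edge of the result to a walk from hub to hub, using shortest paths inside the atoms at its two ends. Add these walks to $H$.
\end{enumerate}
\item Second Phase: {\bf entering the next size class.} For each atom $U$:
\begin{enumerate}[(a)]\itemsep0pt
\item Consider the sets of $\cK$ contained in $U$ that have at least $s/p$ vertices. Let $X_U$ consist of the hub and one vertex from each minimal such set.
\item Apply Theorem~\ref{thm:tv} to the complete digraph on $X_U$, with distances measured in $G[U]$. Expand the tour into shortest paths and add it to $H$.
\end{enumerate}
\end{enumerate}
Output $H$.
\caption{Rounding a fractional solution to a tour.}\label{alg:round}
\end{algorithm}

\begin{lemma}[First Phase]\label{lem:first}
The first phase costs $O(\eps^{-2})\Lambda$. Afterwards $H$ is a subtour that visits all hubs, including all vertices outside the atoms.
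\end{lemma}

\begin{proof}
By laminarity, each set of $\cT$ contains or avoids each atom, so it survives the contraction. It meets $B$ and misses $r\in B$. Property (B1) holds because the atoms are disjoint and all sets involved belong to $\cK$. Property (B2) holds because $a_e+\rho_e\le w_e$. Property (B3) follows from Lemma~\ref{lem:thresh}, all of whose terms are nonnegative. We therefore have a backbone instance.

Consider an edge $e=(u,v)$ of the contracted graph. Each set of $\cK$ that it enters is in $\cT$ or is contained in the atom $v$. Hence $w_e\le a_e+\rho_e+t_v/3$. By Theorem~\ref{thm:lp}(c), extending $e$ to the two hubs adds at most $t_u/3+t_v/3$. In an Eulerian multiset each vertex is a tail as often as it is a head. So the extended multiset has $w$-cost at most the $c'$-cost of the original. It is Eulerian and connects every hub to $B$.
\end{proof}

\begin{lemma}[Second Phase]\label{lem:second}
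The second phase costs at most $115\Lambda$, and $|X_U|\le p+1$ for every atom. Afterwards $H$ visits every $L\in\cK$ with $|L|\ge s/p$.
\end{lemma}

\begin{proof}
By the invariant, $|U|<s$. The minimal sets chosen in $U$ are disjoint and have at least $s/p$ vertices each, so there are fewer than $p$ of them. A set $L\in\cK$ with $|L|\ge s/p$ that was missed at the start of the iteration lies in an atom and contains one of these minimal sets. So it is now visited.

To bound the cost, we build a circulation $x^U$ in $G[U]$. Start with the restriction of $x$. For each edge $e$ entering $U$, send $x_e$ along a shortest path from the hub to the head of $e$. For each edge $e$ leaving $U$, send $x_e$ along a shortest path from the tail of $e$ to the hub. Since $d_x(U)\le2$,
\[
w^Tx^U\le\sum_{e\in E(G[U])}w_ex_e+4\val(U).
\]
Let $S\subseteq U$ be nonempty and avoid the hub. An edge entering $S$ from outside $U$ has been replaced by a path that also enters $S$. Thus $d_{x^U}(S)\ge d_x(S)\ge1$. Because $x^U$ is a circulation, the same bound holds for all nonempty $S\subsetneq U$.

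Apply Theorem~\ref{thm:split} to $x^U$ with $X=X_U$. Replace each walk between distinct vertices of $X_U$ by a single edge, and discard the others. The result is feasible for \ref{lp1} on $X_U$ and costs at most $w^Tx^U$. These bounds sum to at most $\Lambda+4\Lambda$ over the atoms, and Theorem~\ref{thm:tv} loses a factor $23$.
\end{proof}

We can now conclude Theorem~\ref{thm:main}.

\begin{ntheorem}{\ref{thm:main}}
For any $\eps\in(0,1)$, which may depend on $n$, we can find a tour of cost $O(\eps^{-3})\beta^*$ in $m^{1+o(1)}n^{\eps}$ time.
\end{ntheorem}

\begin{proof}
The invariant holds for $s=n$, since no set of $\cK$ contains $r$, and Lemma~\ref{lem:second} maintains it. In the last iteration there are no atoms, so $H$ becomes a tour by Lemma~\ref{lem:first}. There are $\lceil1/\eps\rceil+1$ iterations, each of cost $O(\eps^{-2})\Lambda$, and $\Lambda\le\beta^*/(1-\delta)$.

Since $1/\delta=p^{O(1)}\log^{O(1)}n$, Theorem~\ref{thm:lp} takes $m^{1+o(1)}p^{O(1)}$ time. Each application of Theorem~\ref{thm:backbone} has the same bound. The extensions in the first phase use one shortest path in-tree and one out-tree per atom, and their multiplicities are subtree sums. The second phase uses at most $p+1$ shortest path computations per atom. It also makes at most $n$ applications of Theorem~\ref{thm:tv}, each taking $(p\log n)^{O(1)}$ time. The atoms are disjoint, so the total time is $m^{1+o(1)}p^{O(1)}$.

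Each of the polynomially many randomized calls uses fresh random bits, so all succeed with high probability. Finally, run the algorithm with $\eps$ divided by a sufficiently large absolute constant, or with $1/\log_2n$ if that is larger. This gives the stated bounds.
\end{proof}

\end{document}
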